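\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Sharp decay for damped waves]{Sharp decay rates for the damped wave equation with imperfect geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study damped waves on a closed surface when the damping controls all geodesics but one, which is closed and hyperbolic. For data with $\delta$ extra derivatives we bound the energy by $\exp(-(1+o(1))\sqrt{8\delta\lambda At})$. Here $\lambda$ is the Lyapunov exponent of that geodesic, and $A$ is the least total damping along a geodesic carrying a bounded normal Jacobi field. We show that this is the exact rate on every surface of revolution, for any such damping. Finally we show that a lower bound $e^{-C\sqrt t}$ needs no symmetry. It never holds for a Kupka--Smale metric, but it holds after a $C^2$-small perturbation of any metric which is not Anosov.
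\end{abstract}

\maketitle

\section{Introduction}

In this paper we study how fast damped waves lose energy on a closed surface when geometric control fails along a single hyperbolic closed geodesic $\gamma$. There is then no uniform decay in the energy space, so one compares the energy at time $t$ with the squared $H^{1+\delta}\times H^\delta$ norm of the data. Let $f_\delta(t)$ be the best constant. Christianson \cite{Ch} proved that $f_\delta(t)\le Ce^{-c\sqrt t}$; see also \cite{CSVW}. We start from the theorem of Burq and Christianson \cite[Theorem 1]{BC}, that $f_\delta(t)\ge C^{-1}e^{-C\sqrt t}$ in one example. The example is a torus of revolution whose effective potential is exactly quadratic near $\gamma$, with an even, rotation invariant damping. In contrast, the decay is exponential in an example of Lebeau \cite{Le}, and on every Anosov surface by the theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN}, which followed \cite{Sc,Jin}. Thus the rate depends on the global dynamics, and it is asked in \cite{CSVW} which global assumptions improve it. To our knowledge, neither the constant in the exponent nor an example without symmetry was known.

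Let $\lambda$ be the Lyapunov exponent of $\gamma$. Let $A$ be the least integral of the damping along a geodesic on which the stable and unstable manifolds of $\gamma$ are tangent. We prove that on every surface
\[
\limsup_{t\to\infty}\frac{\log f_\delta(t)}{\sqrt t}\le-\sqrt{8\delta\lambda A}.
\]
On every surface of revolution the limit exists and equals the right hand side, with no symmetry assumption on the damping. The constant has a simple origin. A wave of frequency $e^L$ can linger near $\gamma$ for a time $L/\lambda$, and then it pays a factor $e^{-A}$ in energy to come back. One then maximizes $\exp(-2\delta L-\lambda At/L)$ over $L$.

We also prove the lower bound of \cite{BC} without integrability, whenever $\gamma$ has a homoclinic separatrix or a suitable homoclinic tangency. Such a tangency can be created by a $C^2$-small perturbation of any metric which is not Anosov. This gives a converse to \cite{DJN}: if the damping misses a hyperbolic closed geodesic, the decay is robustly faster than $e^{-C\sqrt t}$ only on Anosov surfaces. We do not find the exact constant for a general non-integrable metric. Nor do we find a condition on a single metric which is both necessary and sufficient for the rate $e^{-C\sqrt t}$.

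The proofs work in the time domain and do not separate variables. The upper bound uses propagation up to a local Ehrenfest time, as in \cite{AN,Ri,DJN}, and a commutator form of the uncertainty principle, as in Dyatlov \cite{Dy}. The lower bounds follow wave packets, in the spirit of Ralston \cite{Ra}, along pseudo-orbits. The role of contact between stable and unstable manifolds was brought out for scattering resonances at a hyperbolic fixed point by Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ}. The tangencies we use are of the globally resonant type of Gonchenko and Shilnikov \cite{GS}; see also \cite{DGG}. Their construction follows the strategy of Newhouse \cite{Ne} and relies on a theorem of Contreras and Oliveira \cite{CO}.

\subsection{Organization}
In \S\ref{S:upper} we prove the upper bound. In \S\ref{S:integrable} we show that it is exact for a class of integrable flows, which includes the example of \cite{BC}. In \S\ref{S:nosym} we prove the lower bound without symmetry, and in \S\ref{S:dense} we perturb non-Anosov metrics.

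\section{Imperfect geometric control: the upper bound}\label{S:upper}

In this section we prove an estimate valid on every surface. Throughout the paper $(M,g)$ is a smooth closed connected surface, $0\le a\in C^\infty(M)$, and we consider complex solutions of
\begin{equation}\label{dwe}
(\partial_t^2-\Delta+a\partial_t)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
For $\delta>0$ we set
\[
f_\delta(t)=\sup\big\{\|\nabla u(t)\|^2+\|\partial_tu(t)\|^2:\ \|(u_0,u_1)\|_{H^{1+\delta}\times H^\delta}\le1\big\}.
\]
Let $p=|\xi|$ and let $\ph^t=\exp(tH_p)$ be the geodesic flow. Let $\gamma$ be a hyperbolic closed geodesic of length $\ell$, with multipliers of modulus $e^{\pm\lambda\ell}$, $\lambda>0$. We write $\pm\gamma$ for its two lifts to $S^*M$. The control assumption is
\begin{equation}\label{H}
\text{the orbits in $S^*M$ on which $a$ vanishes identically are exactly $\pm\gamma$.}
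\end{equation}
We do not require $a$ to vanish near $\gamma$. Put $\cA(w)=\int_\R a(\ph^tw)\,dt\in[0,\infty]$ for $w\in S^*M$, and
\[
A=\inf\{\cA(w):\text{the geodesic through $w$ has a nonzero bounded normal Jacobi field}\},
\]
with $\inf\emptyset=\infty$.

\begin{theorem}\label{T1}
Assume \eqref{H}. Then $A>0$, and for every $\delta>0$,
\[
\limsup_{t\to\infty}t^{-1/2}\log f_\delta(t)\le-\sqrt{8\delta\lambda A}.
\]
\end{theorem}

\begin{remark}\label{R:KS}
If $\cA(w)<\infty$, then $a(\ph^tw)\to0$ as $|t|\to\infty$ by uniform continuity. By \eqref{H}, $w$ then lies on the stable manifold of $\gamma$ or $-\gamma$, and on the unstable manifold of $\gamma$ or $-\gamma$. For $w\notin\pm\gamma$, a bounded normal Jacobi field exists exactly when these manifolds are tangent at $w$. So $A=\infty$ for a Kupka--Smale metric, and then $f_\delta(t)=O(e^{-N\sqrt t})$ for every $N$. Such metrics are generic \cite[Theorem 2.5]{CP}.
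\end{remark}

\subsection{Semiclassical reduction}
We write
\[
L=\log(1/h),\qquad\Lambda=\sqrt{-\Delta},\qquad\Phi_j=\one_{[1/j,j]}(h\Lambda).
\]
For $\rho<1/2$, let $S_\rho$ be the class of symbols supported in $\{1/10\le|\xi|\le10\}$ with $|\partial^\alpha b|\le C_\alpha h^{-\rho|\alpha|}$. We fix a quantization which is self-adjoint on real symbols and use the standard calculus (see \cite{Zw} and \cite[Appendix A]{DJN}). Modulo $O(h^{1-2\rho})$ we have $\Op(b)\Op(b')=\Op(bb')$, $i[\Lambda,\Op(b)]=\Op(H_pb)$, and $\Op(b)\ge0$ if $b\ge0$. Hence $\|\Op(b)\|\le\sup|b|+O(h^{1/2-\rho})$. If $\pi\in S_\rho$ and $|\partial^\alpha b|\le C_\alpha\varrho h^{-\rho|\alpha|}$ on $\supp\pi$, the full expansion of a product gives
\begin{equation}\label{prod}
\Op(b)\Op(\pi)=\varrho\Op(\pi')+O(h^\infty),\qquad\pi'\in S_\rho,\quad\supp\pi'\subset\supp\pi.
\end{equation}
Fix $\chi_0\in C_c^\infty((1/9,9);[0,1])$ equal to $1$ on $[1/8,8]$. A function on $S^*M$ is made into a symbol by extending it homogeneously of degree $0$ and multiplying by $\chi_0(|\xi|)$.

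Solving order by order, we find a classical pseudodifferential operator $B$ with
\[
B+i\Lambda+a/2\in\Psi^{-1},\qquad B^2+aB-\Delta\in\Psi^{-\infty}.
\]
We put
\[
S(t)=\exp t(-i\Lambda-a/2+R_h),\qquad R_h=(B+i\Lambda+a/2)\chi_0(h\Lambda)=O(h).
\]
Thus $\|S(t)\|\le e^{Cht}$. We use $S(t)$ only for $0\le t\le L^3$, and all remainders are uniform in this range.

\begin{lemma}\label{L:cons}
Let $Q=h\Lambda$, or let $Q=\Op(q)$ with $q\in S_0$ real and $H_pq=0$. Let $\Omega$ be a bounded interval and let $\Omega'\subset\R$ be at distance at least $d$ from $\Omega$. Then for every $k$,
\[
\|\one_{\Omega'}(Q)S(t)\one_\Omega(Q)\|\le C_k\big(h(1+t)/d\big)^k.
\]
The same holds for $S(t)^*$.
\end{lemma}

\begin{proof}
The $j$-fold commutator of $Q$ with the generator of $S(t)$ is $O(h^j)$. By Duhamel's formula, $\|\operatorname{ad}_Q^kS(t)\|\le C_k(h(1+t))^k$. Write $\overline\Omega=[c-s,c+s]$. If $W=\one_{\Omega'}(Q)W\one_\Omega(Q)$, then
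\[
(s+d)\|W\|\le\|(Q-c)W\|\le\|[Q,W]\|+s\|W\|.
\]
So $\|W\|\le d^{-1}\|[Q,W]\|$, and we apply this $k$ times.
\end{proof}

Let $\cU(t)=e^{t\cG}$ be the contraction semigroup of \eqref{dwe} on $(H^1/\mathbb C)\times L^2$, with the energy norm.

\begin{lemma}\label{L:red}
For $0\le t\le L^3$,
\[
\|\cU(t)\Phi_2\|\le C\|S(t)\Phi_3\|+O(h^\infty),\qquad f_\delta(t)\ge ch^{2\delta}\|S(t)\Phi_2\|^2-O(h^\infty).
\]
\end{lemma}

\begin{proof}
Let $v=\Phi_3v$ be a unit vector. By Lemma \ref{L:cons} with dyadic sets $\Omega'$, we have $(1-\Phi_4)S(t)v=O(h^\infty)$ in every Sobolev norm. Hence $S(t)v$ solves \eqref{dwe} with data $(v,Bv)$ up to $O(h^\infty)$. By Duhamel's formula it differs from the exact solution by $O(h^\infty)$. Its energy is comparable to $h^{-2}\|S(t)v\|^2$, up to $O(h^\infty)$, and this gives the second inequality.

Let $\bar B$ be the complex conjugate of $B$. The operator $B-\bar B$ is elliptic of order $1$. So data of unit energy in the range of $\Phi_2$ can be written, modulo $O(h^\infty)$, as $(v_+,Bv_+)+(v_-,\bar Bv_-)$ with $v_\pm=\Phi_3v_\pm=O(h)$. Since \eqref{dwe} has real coefficients, the first inequality follows.
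\end{proof}

\subsection{Weakly damped geodesics}
We use the criterion of Sacker and Sell \cite{SS}: \emph{a compact invariant subset of $S^*M$ is hyperbolic if and only if none of its geodesics carries a nonzero bounded normal Jacobi field.} (Their condition that the stable dimension be the same on all minimal sets is automatic here, because the linearized flow preserves area.)

The sets $\{\cA\le D\}$ are compact and invariant. They decrease to $\pm\gamma$ as $D\to0$. Since $\pm\gamma$ is an isolated invariant set, they equal $\pm\gamma$ for small $D$. This proves $A>0$.

\begin{lemma}\label{L:dyn}
Let $0<D'<A$ and $\sigma,s_0>0$.
\begin{enumerate}
\item If $w\in S^*M$ and $\int_0^ta(\ph^sw)\,ds\le D'$, then
\[
\|d\ph^t(w)\|\ge C^{-1}e^{(\lambda-\sigma)t},\qquad|\partial^\alpha\ph^t(w)|\le C_\alpha e^{(\lambda+\sigma)|\alpha|t}.
\]
The same holds for the backward flow.
\item As $T\to\infty$, the set $Z_T=\{w\in S^*M:\int_{-T}^Ta(\ph^sw)\,ds\le D'\}$ is covered by $e^{o(T)}$ tubes. Each tube is the neighbourhood of radius $Ce^{-(\lambda-\sigma)T}$ of a segment $\{\ph^sw_i:|s|\le s_0\}$ with $w_i\in Z_T$.
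\end{enumerate}
\end{lemma}

\begin{proof}
Since $D'<A$, the set $K=\{\cA\le D'\}$ is hyperbolic. By Remark \ref{R:KS}, all invariant measures on $K$ are carried by $\pm\gamma$. Hence $K$ has zero topological entropy, and its expansion and contraction rates over time $t$ are $e^{\pm(\lambda+o(1))t}$, uniformly on $K$.

Extend the invariant cones to a neighbourhood $V$ of $K$ \cite[Chapters 6 and 17]{KH}. If $V$ and $\epsilon_0$ are small, two standard facts follow. First, along an orbit segment of length $t$ in $V$, the norm of $d\ph^t$ lies between $C^{-1}e^{(\lambda-\sigma)t}$ and $Ce^{(\lambda+\sigma/2)t}$. Second, two orbits which stay in $V$ and $\epsilon_0$-close for $|t|\le T$ are $Ce^{-(\lambda-\sigma)T}$-close at $t=0$, up to a time shift of size at most $s_0$.

The compact sets $Z_T$ decrease to $K$. So a segment with total damping at most $D'$ lies in any prescribed neighbourhood of $K$, apart from two end pieces of bounded length. This gives the bounds on $d\ph^t$ in (1), for the segment and for all its subsegments. The bounds on higher derivatives follow by induction from the variational equations.

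For (2), let $\sigma'>0$. Since the entropy is zero, there is $t_*$ such that some neighbourhood of $K$ is covered by at most $e^{\sigma't_*}$ sets whose images under $\ph^t$, $0\le t\le t_*$, have diameter less than $\epsilon_0$. Sort the points of $Z_T$ by the sets they visit at multiples of $t_*$. The end pieces cost a constant factor. We obtain at most $C_{\sigma'}e^{2\sigma'T}$ classes, in each of which orbits stay $\epsilon_0$-close for $|t|\le T$. By the second fact each class lies in one tube.
\end{proof}

\subsection{Microlocal estimates}
The main step is the following estimate at a fixed frequency.

\begin{proposition}\label{P:high}
Assume \eqref{H} and let $0<\kappa<\lambda A$. Then for $0\le t\le L^3$,
\[
\|S(t)\Phi_3\|\le Ce^{-\kappa t/(2L)}+O(h^\infty).
\]
\end{proposition}

\begin{proof}
Fix $\kappa/\lambda<D<D'<A$, a small $\epsilon=1/N$ with $N\in\mathbb N$, and then $0<\sigma\ll\epsilon^2$. Put
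\[
\rho=\tfrac12-\sigma,\qquad T=\frac{\rho L}{\lambda+\sigma},\qquad T'=\Big(\frac1\lambda+\epsilon\Big)L.
\]
We will prove
\begin{equation}\label{onestep}
\|S(T')\Phi_4\|\le e^{-D/2}+\sqrt\epsilon+o(1).
\end{equation}
By Lemma \ref{L:cons}, $S(nT')\Phi_3=(S(T')\Phi_4)^n\Phi_3+O(h^\infty)$. So \eqref{onestep} with $\epsilon$ small implies the proposition.

\emph{Step 1: weights.} Let $F$ be smooth with $0\le F'\le1$, $F(s)=s$ for $s\le D$, and $F$ constant for $s\ge D'$. Set
\[
m_t^\pm=F\Big(\int_0^ta\circ\ph^{\pm s}\,ds\Big),\qquad m^\pm=m^\pm_T.
\]
By Lemma \ref{L:dyn}(1), these symbols are bounded in $S_\rho$ for $t\le T$. Also $(\partial_t+H_p)m_t^-\le a$. If $u(t)=S(t)u$ with $\|u\|\le1$, then
\[
\frac d{dt}\langle\Op(e^{m_t^-})u(t),u(t)\rangle
=\big\langle\Op\big(e^{m_t^-}((\partial_t+H_p)m_t^--a)\big)u(t),u(t)\big\rangle+O(h^{2\sigma})\le Ch^{2\sigma}.
\]
We integrate, and argue in the same way for the adjoint. This gives
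\begin{equation}\label{weights}
\|\Op(e^{m^-/2})S(T)\|\le1+o(1),\qquad\|\Op(e^{m^+/2})S(T)^*\|\le1+o(1).
\end{equation}
Note that $m^++m^-\ge D$ outside $Z_T$.

\emph{Step 2: dispersion near $Z_T$.} Take the $h^{-o(1)}$ tubes of Lemma \ref{L:dyn}(2) and enlarge them to conic tubes $\cT_i$ of radius $r=C'e^{-(\lambda-\sigma)T}$, truncated to $1/9\le|\xi|\le9$. We have $h^\rho\le r\le h^{1/2-C\sigma}$. By mollifying indicator functions we find $\pi=\sum\pi_i$ with $0\le\pi\le1$ and $\pi=1$ on $Z_T$. Here $\pi$ and the $\pi_i\ge0$ are bounded in $S_\rho$, and $\supp\pi_i\subset\cT_i$. Put $\Pi=\Op(\pi)$ and $\Pi_i=\Op(\pi_i)$. We claim that
\begin{equation}\label{disp}
\|\Pi S(t)\Pi\|=o(1),\qquad\epsilon^2L\le t\le\epsilon L.
\end{equation}
It suffices to bound each $\|\Pi_jS(t)\Pi_i\|$ by a fixed positive power of $h$.

For $b$ in a bounded subset of $S_0$, differentiating $S(t-s)\Op(b\circ\ph^{t-s})S(s)$ in $s$ gives
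\begin{equation}\label{egorov}
\Op(b)S(t)=S(t)\Op(b\circ\ph^t)+O(he^{Ct}).
\end{equation}
The constant $C$ in the exponent depends only on the flow, so $e^{Ct}\le h^{-1/10}$ for small $\epsilon$. If $s_0$ is small, $\ph^t(\cT_i)$ lies well inside one of a fixed finite family of flow boxes. Let $\chi\in S_0$ be supported in this box and equal to $1$ on a neighbourhood of fixed size of $\ph^t(\cT_i)$. Let $v=S(t)\Pi_iu$ with $\|u\|=1$. By \eqref{egorov}, $v$ is microlocalized inside $\{\chi=1\}$ up to $O(he^{Ct})$. So we need only consider tubes $\cT_j$ which meet $\supp\chi$, and these lie in the box.

In the box take transverse coordinates $y_1,y_2$, homogeneous of degree $0$, with $H_py_1=H_py_2=0$ and $\{y_2,y_1\}\ge c>0$. The transverse differential of $\ph^t$ at $w_i$ preserves area and has norm at least $ce^{(\lambda-\sigma)t}$. Hence, after a rotation and a translation of $(y_1,y_2)$, the function $y_2\circ\ph^t$ vanishes on the axis of $\cT_i$ and has differential $O(e^{-(\lambda-\sigma)t})$ there. Its derivatives of order $k\ge2$ are $O(e^{Ckt})$. So \eqref{prod} applies with $\varrho=re^{-(\lambda-\sigma)t}$, and with \eqref{egorov} it gives
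\[
\|\Op(\chi y_2)v\|\le Cre^{-(\lambda-\sigma)t}+Che^{Ct}.
\]
On $\cT_j$ we have $|y_1-c_j|\le C_1r$ for a constant $c_j$. Choose $G$ with $0\le G'\in C_c^\infty(\R)$ and $G'=1$ on $[-C_1,C_1]$, and put $b=\chi G((y_1-c_j)/r)\in S_\rho$. Inside $\{\chi=1\}$ we have $r\{\chi y_2,b\}\ge c\pi_j^2$. The sharp G\aa rding inequality now yields
\begin{align*}
c\|\Pi_jv\|^2&\le\frac rh\big|\langle[\Op(\chi y_2),\Op(b)]v,v\rangle\big|+Ch^{2\sigma}\\
&\le C\frac{r^2}he^{-(\lambda-\sigma)t}+Cre^{Ct}+Ch^{2\sigma}.
\end{align*}
The first term is $O(h^{(\lambda-\sigma)\epsilon^2-C\sigma})$. Since $\sigma\ll\epsilon^2$, this proves \eqref{disp}.

\emph{Step 3: choice of a time.} Let $\tau=\epsilon^2L$ and let $W=e^{-Ch\tau}S(\tau)$, a contraction. Using a unitary dilation of $W$, we see that the squared norm of the map $u\mapsto(\Pi W^ju)_{0\le j<N}$ is at most the norm of the self-adjoint block matrix with entries $\Pi W^{j-k}\Pi$ for $j\ge k$. By \eqref{disp}, that norm is at most $1+o(1)$.

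Let $u=\Phi_4u$ and $v=\Phi_5v$ be unit vectors. Applying the last bound to $S(T)u$, we find $t=T+j\tau$, $0\le j<N$, such that $u'=S(t)u$ satisfies $\|\Pi u'\|\le\sqrt\epsilon+o(1)$. Put $v'=S(T'-t)^*v$. Both $t$ and $T'-t$ are at least $T$, so \eqref{weights} applies to $u'$ and $v'$. By Lemma \ref{L:cons}, both have frequencies where $\chi_0=1$, up to $O(h^\infty)$. Therefore
\[
\langle(1-\Pi)u',v'\rangle=\big\langle\Op\big((1-\pi)e^{-(m^++m^-)/2}\big)\Op(e^{m^-/2})u',\Op(e^{m^+/2})v'\big\rangle+o(1)
\]
has modulus at most $e^{-D/2}+o(1)$. Since $\langle S(T')u,v\rangle=\langle u',v'\rangle$ and $S(T')u=\Phi_5S(T')u+O(h^\infty)$, we obtain \eqref{onestep}.
\end{proof}

\subsection{High frequency estimates imply sub-exponential damping}

\begin{proof}[Proof of Theorem \ref{T1}]
We first need a rough bound, to deal with low frequencies. Let $(\cG-i\tau)U=R$ with $h=1/|\tau|$ small. The operator $\cG$ is a bounded perturbation of the undamped generator, so $\|(1-\Phi_2)U\|\le Ch(\|U\|+\|R\|)$. By Lemma \ref{L:red} and Proposition \ref{P:high}, $\|\cU(T)\Phi_2\|\le1/2$ for $T=C_0L$ with $C_0$ large. From
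\[
U=e^{-i\tau T}\cU(T)U-\int_0^Te^{-i\tau s}\cU(s)R\,ds
\]
we get $\|U\|\le C\log|\tau|\,\|R\|$. Moreover $\cG$ has compact resolvent and, by unique continuation, no imaginary eigenvalue. For a bounded semigroup with these properties, the theorem of Batty and Duyckaerts \cite{BD} gives $\|\cU(t)\cG^{-1}\|\le Ce^{-c\sqrt t}$. Hence
\[
\|\cU(t)\cG^{-k}\|\le\|\cU(t/k)\cG^{-1}\|^k\le C_ke^{-c\sqrt{kt}}.
\]
Given $N$, choose $k$ large and then $\epsilon$ small. We find that
\[
\|\cU(t)\one_{[0,\exp(\epsilon\sqrt t)]}(\Lambda)\|\le C_ke^{(k\epsilon-c\sqrt k)\sqrt t}\le Ce^{-N\sqrt t}.
\]

Split the remaining frequencies into dyadic blocks $h^{-1}=e^L$ with $L\ge\epsilon\sqrt t$. For large $t$ we have $t\le L^3$. On data of unit $H^{1+\delta}\times H^\delta$ norm, each block contributes at most $Ce^{-\delta L}(e^{-\kappa t/(2L)}+O(h^\infty))$ to the energy norm. The terms $O(h^\infty)$ add up to $O(e^{-N\sqrt t})$. For $\delta'<\delta$ we have $\delta'L+\kappa t/(2L)\ge\sqrt{2\delta'\kappa t}$, so the other terms add up to $O(e^{-\sqrt{2\delta'\kappa t}})$. We square, and let $N\to\infty$, $\delta'\to\delta$ and $\kappa\to\lambda A$.
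\end{proof}

\section{Optimality: the case of an integrable flow}\label{S:integrable}

In this section we show that Theorem \ref{T1} is exact under the following assumption on the metric:
\begin{equation}\label{Int}
\left\{\begin{array}{l}
\text{there is a flow invariant $q\in C^\infty(S^*M)$ whose Hessian transverse}\\
\text{to $\gamma$ is nondegenerate, and no orbit connects $\gamma$ and $-\gamma$.}
\end{array}\right.
\end{equation}
Note that $dq=0$ on $\gamma$ automatically, by hyperbolicity.

\begin{theorem}\label{T2}
Assume \eqref{H} and \eqref{Int}. Then $A=\inf\{\cA(w):w\notin\pm\gamma\}$, and for every $\delta>0$,
\[
\lim_{t\to\infty}t^{-1/2}\log f_\delta(t)=-\sqrt{8\delta\lambda A}.
\]
\end{theorem}

\begin{remark}
Assumption \eqref{Int} holds for every hyperbolic closed geodesic of a surface of revolution $dz^2+R(z)^2d\theta^2$. Indeed, let $q$ be the Clairaut integral. Since $dq=0$ on $\gamma$, the geodesic is a parallel, with $R'=0$ and $R''=\lambda^2R$. So the Hessian is nondegenerate, and $q$ has opposite signs on $\gamma$ and $-\gamma$. The damping may depend on both $z$ and $\theta$. In the example of \cite{BC} we have $\lambda=1$, and Theorem \ref{T2} reads
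\[
\log f_\delta(t)\sim-\Big(8\delta t\int_0^{2\pi}\frac{a(z)\,dz}{\sqrt{1-R(z)^{-2}}}\Big)^{1/2}.
\]
\end{remark}

\subsection{Wave packets}
Fix $\rho<1/2$. For a set $X\subset\{1/4\le|\xi|\le4\}$, let $\chi_X\in S_\rho$ take values in $[0,1]$, equal $1$ within distance $h^\rho$ of $X$, and be supported within distance $2h^\rho$ of $X$. Mollification gives such symbols with bounds independent of $X$. We say that $v$ is \emph{concentrated on} $X$ if $v=\Op(\chi_X)v+O(h^\infty)$. For $w\in S^*M$, let $v_w=\Phi_2v_w$ be a unit vector concentrated on $\{w\}$, for instance a projected coherent state.

\begin{proposition}\label{P:packet}
There is $C_0$, depending only on the flow, with the following property. Let $w\in S^*M$, $w\in Y\subset\{1/3\le|\xi|\le3\}$, $t\le L^3$, and $h^\rho\le r\le h^\sigma$ with $\sigma>0$ fixed. Assume that for all integers $0\le n\le t$:
\begin{enumerate}
\item $S(n)v_w$ is concentrated on the $r$-neighbourhood $Y_r$ of $Y$, uniformly in $n$;
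\item every sequence $w=w_0,w_1,\dots,w_n$ in $Y$ with $d(\ph^1w_j,w_{j+1})\le C_0r$ satisfies $d(w_n,\ph^nw)\le h^\sigma$.
\end{enumerate}
Then
\[
f_\delta(t)\ge ch^{2\delta}\exp\Big(-\int_0^ta(\ph^sw)\,ds\Big)-O(h^\infty).
\]
\end{proposition}

\begin{proof}
Let $X_n$ be the closed $3r$-neighbourhood of the set of endpoints $w_n$ of the sequences in (2). A point of $\supp\chi_{Y_r}\cap\ph^1(\supp\chi_{X_n})$ is within $3r$ of a point of $Y$. For $C_0$ large, that point of $Y$ prolongs one of the sequences. So the intersection lies in $X_{n+1}$, and Egorov's theorem for time $1$ gives
\[
(1-\Op(\chi_{X_{n+1}}))\Op(\chi_{Y_r})S(1)\Op(\chi_{X_n})=O(h^\infty),
\]
uniformly in $n$. Let $v(s)=S(s)v_w$ and $e_n=\|(1-\Op(\chi_{X_n}))v(n)\|$. By (1),
\[
e_{n+1}\le(1+Ch^{1/2-\rho})e_n+O(h^\infty),\qquad e_0=O(h^\infty).
\]
Since $n\le L^3$, we get $e_n=O(h^\infty)$. By (2) and Egorov's theorem for times in $[0,1]$, $v(s)$ is $O(h^\infty)$ outside a ball of radius $Ch^\sigma$ about the base point of $\ph^sw$. Hence
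\[
\frac d{ds}\|v\|^2=-\langle av,v\rangle+O(h)\|v\|^2\ge-\big(a(\ph^sw)+Ch^\sigma\big)\|v\|^2-O(h^\infty).
\]
We integrate and apply Lemma \ref{L:red}.
\end{proof}

\subsection{Closed geodesics near a homoclinic orbit}\label{S:nf}
Let $P_0$ be the Poincar\'e map of $\gamma$. If the multipliers are negative, we replace $P_0$ by its square and $\ell$ by $2\ell$. By Sternberg's theorem in its area preserving form \cite{St,BLW}, the section has smooth area preserving coordinates in which
\[
P_0(x,y)=\big(\mu(I)x,\ y/\mu(I)\big),\qquad I=xy,\qquad\mu(0)=e^{\lambda\ell}.
\]
We also use the area preserving coordinates $(\theta,I)$. Here $\theta=\log|x|$ near the unstable axis and $\theta=-\log|y|$ near the stable axis. A passage from the stable to the unstable axis reads
\begin{equation}\label{passage}
P_0^k(\theta,I)=\big(\theta+\log|I|+k\log\mu(I),\ I\big).
\end{equation}
A homoclinic orbit $\eta$ meets the section at points $z^-=(x^-,0)$ and $z^+=(0,y^+)$. The flow along $\eta$ defines a germ $P_1$ with $P_1z^-=z^+$.

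\begin{lemma}\label{L:closed}
Let $\tilde I$ be $P_0$-invariant and equal to $I$ times a smooth nonvanishing function. Let $z(s)$ be a smooth curve through $z(0)=z^-$, transverse to the unstable axis, on which $\tilde I\circ P_1=\tilde I$. Then for large $k$ there is $s_k$, with $|s_k|\asymp e^{-\lambda\ell k}$, such that $P_0^kP_1z(s_k)=z(s_k)$.

The corresponding closed geodesics $\gamma_k$ have length $k\ell+O(1)$, converge to $\gamma\cup\eta$, and pass within $Ce^{-\lambda\ell k/2}$ of $\gamma$. If $a=0$ on $\gamma$, then $\int_{\gamma_k}a\to\int_\eta a$.
\end{lemma}

\begin{proof}
The $x$-coordinate of $P_1z(s)$ is $c's+O(s^2)$ with $c'\ne0$. So for $s=O(e^{-\lambda\ell k})$, the $x$-coordinate of $P_0^kP_1z(s)$ is $(c'+o(1))se^{\lambda\ell k}$. By the intermediate value theorem it equals that of $z(s)$ for some $s=s_k$. The two points then coincide, because $(x,\tilde I)$ are coordinates near $z^-$. At the $j$th return we have $|x|+|y|\le C(e^{-\lambda\ell j}+e^{-\lambda\ell(k-j)})$. The other statements follow from this and dominated convergence.
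\end{proof}

\subsection{Wave packets imply the exact rate}

\begin{proof}[Proof of Theorem \ref{T2}]
Normalize $q=0$ on $\gamma$, and extend $q$ homogeneously of degree $0$. The field $H_q$ commutes with $H_p$, is tangent to $S^*M$ and to the level sets of $q$, and lies in the contact plane. Also $|H_q|\asymp|dq|$.

By Remark \ref{R:KS} and \eqref{Int}, an orbit $\eta\ne\pm\gamma$ with $\cA(\eta)<\infty$ is homoclinic to $\gamma$, after reversing its direction if necessary. On $\eta$ we have $dq\ne0$, so $H_q$ gives a nonzero bounded normal Jacobi field. This proves the formula for $A$. By Theorem \ref{T1}, it remains to show that for each such $\eta$,
\begin{equation}\label{goal}
\liminf_{t\to\infty}t^{-1/2}\log f_\delta(t)\ge-\sqrt{8\delta\lambda\cA(\eta)}.
\end{equation}

Fix a small $\sigma>0$ and put
\[
L=\sqrt{\frac{\lambda\cA(\eta)t}{2\delta}},\qquad\rho=\tfrac12-\sigma,\qquad r=h^{1/2-3\sigma},\qquad\beta=\tfrac12-5\sigma.
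\]
On the section, $q$ vanishes on both axes and has nondegenerate Hessian. So Lemma \ref{L:closed} applies with $\tilde I=q$. Take $k=\lfloor2\beta L/(\lambda\ell)\rfloor$. On $\gamma_k$ the function $q$ has a constant value $E$ with $|E|\asymp h^{2\beta}$, and there is $w\in\gamma_k$ with $|dq(w)|\le Ch^\beta$. Let $\cN$ be a fixed neighbourhood of $\gamma\cup\eta$ in $S^*M$ in which $|q|\le C|dq|^2$. We verify the assumptions of Proposition \ref{P:packet} for
\[
Y=(\{q=E\}\cap\cN)\cup(S^*M\setminus\cN).
\]

\emph{Assumption (1).} Let $Q=\Op(q)$. Let $\pi_z\in S_\rho$ be real and supported within $2h^\rho$ of a point $z$. Applying \eqref{prod} repeatedly, we get for every $j$
\[
(Q-q(z))^j\Op(\pi_z)=O\big(h^{j\rho}(|dq(z)|+h^\rho)^j\big),\qquad(h\Lambda-p(z))^j\Op(\pi_z)=O(h^{j\rho}).
\]
Thus, up to $O(h^\infty)$, the range of $\Op(\pi_z)$ lies in the spectral subspace of $Q$ for the interval of radius $h^{\rho-\sigma}(|dq(z)|+h^\rho)$ about $q(z)$. It also lies in the spectral subspace of $h\Lambda$ for the interval of radius $h^{\rho-\sigma}$ about $p(z)$.

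Take $z=w$ and use Lemma \ref{L:cons}. Up to $O(h^\infty)$, the vector $S(n)v_w$ has $Q$-spectrum within $Ch^{\rho+\beta-\sigma}$ of $E$, and $h\Lambda$-spectrum within $Ch^{\rho-\sigma}$ of $1$. By orthogonality of spectral subspaces, $\Op(\pi_z)S(n)v_w=O(h^\infty)$ unless
\begin{equation}\label{window}
|p(z)-1|\le Ch^{\rho-\sigma},\qquad|q(z)-E|\le Ch^{\rho-\sigma}(|dq(z)|+h^\beta).
\end{equation}
Suppose that \eqref{window} holds and that the radial projection of $z$ lies in $\cN$. Since $|q|\le C|dq|^2$ and $h^{\rho-\sigma}\ll h^\beta$, we have $|dq(z)|\ge ch^\beta$. Following the gradient of $q$, we find that $z$ is within $Ch^{\rho-\sigma}\ll r$ of $Y$. The same is clear if the projection is not in $\cN$. A partition of unity with $O(h^{-4\rho})$ symbols $\pi_z$ now gives (1).

\emph{Assumption (2).} On $\{q=E\}\cap\cN$ we have $|dq|\ge ch^\beta\gg r$. So in a ball of radius $Cr$ this surface is a single graph of bounded slope. Its tangent planes are spanned by the commuting fields $H_p$ and $H_q$, whose directions are uniformly transverse. Consequently two of its points at distance at most $C_0r$ differ by $\exp(sH_p+s'H_q)$, with $|s|+|s'|\le Cr/h^\beta=Ch^{2\sigma}$. By induction, a sequence as in (2) stays well inside $\cN$ and satisfies
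\[
w_n=\exp(s_nH_p+s_n'H_q)\,\ph^nw,\qquad|s_n|+|s_n'|\le Cnh^{2\sigma}.
\]
Since $n\le L^3$, this gives (2).

Finally, $\gamma_k$ has length $2\beta L/\lambda+O(1)$, so
\[
\int_0^ta(\ph^sw)\,ds\le(1+o(1))\frac{\lambda\cA(\eta)t}{2\beta L}=(1+o(1))\frac{\delta L}\beta.
\]
Proposition \ref{P:packet} gives $\log f_\delta(t)\ge-(2+1/\beta+o(1))\delta L$. As $\sigma\to0$, the constant tends to $4$. Since $4\delta L=\sqrt{8\delta\lambda\cA(\eta)t}$, this is \eqref{goal}.
\end{proof}

\section{Optimality: the case of no symmetry}\label{S:nosym}

In this section we drop \eqref{Int}. We keep the notation of \S\ref{S:nf}. We say that $\gamma$ has a \emph{homoclinic separatrix} if a component of $W^u(\gamma)\setminus\gamma$ is contained in $W^s(\gamma)$. We say that a homoclinic orbit is a \emph{resonant tangency} if $I\circ P_1-I$ has a critical point at $z^-$ with nondegenerate indefinite Hessian. Since $I$ is $P_0$-invariant, this does not depend on the choice of $z^\pm$.

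\begin{theorem}\label{T3}
Assume that $\gamma$ has a homoclinic separatrix or a resonant tangency, and that $a=0$ on $\gamma$. Then for every $\delta>0$ there is $C$ such that
\[
f_\delta(t)\ge C^{-1}e^{-C\sqrt t},\qquad t\ge0.
\]
If \eqref{H} also holds, then $-\log f_\delta(t)\asymp\sqrt t$ as $t\to\infty$.
\end{theorem}

The proof uses orbits which go around many times without separating quickly from their neighbours.

\begin{lemma}\label{L:loops}
Under the assumptions of Theorem \ref{T3}, for every large $n$ there is an orbit segment of length at least $cn^2$ on which $\int a\le Cn$, and along every subsegment of which the differential of the flow has norm at most $e^{Cn}$.
\end{lemma}

\begin{proof}
We construct an orbit made of $n$ loops $P_0^kP_1$, with $|\log|I||\asymp k\asymp n$ in each loop, such that every $dP_1$ is bounded in the variables $(\theta,\log|I|)$. This is enough. Indeed, by \eqref{passage}, $dP_0^k$ is also bounded in these variables. So consecutive complete loops contribute at most $C^n$ to the differential. The change of variables and two incomplete loops contribute $e^{Cn}$. Each loop has length comparable to $n$ and bounded damping.

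Suppose first that there is a resonant tangency. Near $z^-$, the zero set of $I\circ P_1-I$ consists of two transverse curves. At least one of them is transverse to the unstable axis, and on it $d(I\circ P_1)-dI=O(I)$. Hence $dP_1$ is bounded on this curve in the variables $(\theta,\log|I|)$. We go $n$ times around the closed geodesic $\gamma_n$ given by Lemma \ref{L:closed} with $\tilde I=I$.

Suppose now that there is a homoclinic separatrix. Then $P_1$ is defined near a compact arc of the unstable axis which contains a fundamental domain of $P_0$ in its interior, and it maps this arc into the stable axis. So $I\circ P_1=c_1I$ with $c_1$ smooth and nonvanishing, and $dP_1$ is bounded in the variables $(\theta,\log|I|)$.

We check that $c_1>0$. By area preservation, this means that $P_1$ preserves the direction of increasing $\theta$. The separatrix is a cylinder on which the Liouville form is closed. A loop winding once around it in the direction of increasing $\theta$ has period $-\ell$, both in the local unstable manifold and in the local stable manifold. So the two directions agree.

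Start near the arc with $I$ of the sign of $x^-y^+$ and $\log|I|=-Nn$, where $N$ is large. The sign of $I$ is preserved, so the orbit returns near the same arc after each loop. Each loop changes $\log|I|$ by a bounded amount. Hence $\log|I|\in[-2Nn,-Nn/2]$ during $n$ loops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $f_\delta$ is nonincreasing, we may assume $t$ large. Take $n\asymp\sqrt t$ so that the segment of Lemma \ref{L:loops}, starting at $w$, has length at least $t$. Take $L\asymp\sqrt t$ so that $te^{Cn}\le h^{-1/9}$. We apply Proposition \ref{P:packet} with
\[
\rho=1/3,\qquad r=h^{1/3},\qquad\sigma=1/5,\qquad Y=\{1/3\le|\xi|\le3\}.
\]
Assumption (1) follows from Lemma \ref{L:cons}. For (2), let $\zeta_j$ be the displacement of $w_j$ from $\ph^jw$ in exponential coordinates. Then $\zeta_{j+1}=d\ph^1\zeta_j+O(r+|\zeta_j|^2)$, so
\[
|\zeta_j|\le Ch^{-1/9}\big(r+\max_{i<j}|\zeta_i|^2\big).
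\]
By induction $|\zeta_j|\le Ch^{2/9}$, which gives (2). We conclude that $f_\delta(t)\ge ch^{2\delta}e^{-Cn}-O(h^\infty)\ge e^{-C\sqrt t}$. The last statement follows from Theorem \ref{T1}.
\end{proof}

\section{Optimality: the case of a non-Anosov metric}\label{S:dense}

In this section we show that Theorem \ref{T3} applies densely outside the Anosov metrics. All metrics are smooth.

\begin{theorem}\label{T4}
Assume that the geodesic flow of $g$ is not Anosov, and let $\gamma$ be a hyperbolic closed geodesic. Every $C^2$-neighbourhood of $g$ contains a metric for which the continuation $\gamma'$ of $\gamma$ has a resonant tangency. For this metric, $f_\delta(t)\ge C^{-1}e^{-C\sqrt t}$ for every $\delta>0$ and every damping which vanishes on $\gamma'$.
\end{theorem}

Being Anosov is a $C^2$-open condition. On an Anosov surface, $f_\delta$ decays exponentially for all $\delta>0$ and $a\not\equiv0$ \cite[Theorem 6]{DJN}. So we obtain a dichotomy.

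\begin{corollary}
Let $\delta>0$, and let $a\not\equiv0$ vanish near a hyperbolic closed geodesic of $g$. The following are equivalent:
\begin{enumerate}
\item the geodesic flow of $g$ is Anosov;
\item $f_\delta$ decays exponentially for every metric $C^2$-close to $g$;
\item $t^{-1/2}\log f_\delta(t)\to-\infty$ for every metric $C^2$-close to $g$.
\end{enumerate}
\end{corollary}

\begin{remark}
If $a$ vanishes near $\gamma$, then \eqref{H} persists under $C^2$-small perturbations, because $\pm\gamma$ is an isolated hyperbolic set. In that case the metrics of Theorem \ref{T4} satisfy $-\log f_\delta(t)\asymp\sqrt t$. By Remark \ref{R:KS}, such metrics are not Kupka--Smale, so density cannot be improved to genericity.
\end{remark}

\subsection{Almost tangent homoclinic orbits}
Anosov metrics have no conjugate points \cite{Kl}, and they form the $C^2$-interior of the set of metrics without conjugate points \cite{Ru}. Having conjugate points is an open condition, and Kupka--Smale metrics are dense \cite{CP}. So we may assume that $g$ is Kupka--Smale and not Anosov. We then use the theorem of Contreras and Oliveira \cite[Theorem A]{CO}: \emph{for a Kupka--Smale metric on a closed surface, every component of $W^u(\gamma_1)\setminus\gamma_1$ contains a homoclinic orbit, for every hyperbolic closed geodesic $\gamma_1$.}

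The next lemma combines this with the classical argument on boundary leaves of Newhouse and Palis \cite{NP}. A related statement, for the closure of all periodic orbits, is \cite[Theorem D]{CM}.

\begin{lemma}\label{L:class}
The closure $\cK$ of the union of the homoclinic orbits of $\gamma$ is not hyperbolic.
\end{lemma}

\begin{proof}
Suppose that it is. Then $\cK$ has local product structure, since the product of two nearby homoclinic points lies in $W^s(\gamma)\cap W^u(\gamma)$.

If $\cK$ contains the unstable leaves of all its points, it is an attractor. By Poincar\'e recurrence it then contains a neighbourhood of itself. So $\cK=S^*M$ and the flow is Anosov, which is excluded.

Otherwise some $w\in\cK$ is an endpoint of an open arc of its strong unstable leaf which misses $\cK$. The lengths of the forward images of this arc tend to infinity. Choose $t_n\to\infty$ such that the points $\ph^{t_n}w$ converge and the attached arcs leave them in the same direction. For large $n$, these points lie on one local weak stable leaf. If not, the leaf through one of them would cut the arc attached to another at a point of $\cK$.

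Hence a long return maps a local stable leaf into itself, and $w$ lies on the stable manifold of a closed orbit $\gamma_1\subset\cK$. By local product structure again, one component of $W^u(\gamma_1)\setminus\gamma_1$ misses $\cK$. By \cite{CO} this component contains a homoclinic orbit of $\gamma_1$, which is transverse. But $\gamma_1\subset\cK$ is homoclinically related to $\gamma$, so by the inclination lemma that orbit lies in $\cK$. This is a contradiction.
\end{proof}

We write $\mathsf K(t)$ for the Gauss curvature along a given geodesic.

\begin{lemma}\label{L:zero}
For every $\epsilon>0$ there are a homoclinic orbit $\eta$, a function $\chi\in C_c^\infty(\R;[0,1])$ and $s_0\in(-\epsilon,\epsilon)$ such that $J''+(\mathsf K+s_0\chi)J=0$ has a nonzero solution in $L^2(\R)$ along $\eta$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:class} and \cite{SS}, some geodesic in $\cK$ carries a nonzero bounded Jacobi field $J$. Its derivative is bounded too. Let $H=-\partial_t^2-\mathsf K$. Cutting $J$ off smoothly at scale $R$ gives $\psi\in C_c^\infty(\R)$ with $\|H\psi\|=O(R^{-1/2})$ and $\|\psi\|\ge c$. So $\|H\psi\|<\epsilon\|\psi\|$ for large $R$. By continuity the same inequality holds along a nearby homoclinic orbit $\eta$.

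Since $\eta$ is transverse, the Jacobi equation along it has an exponential dichotomy. So $H$ is invertible, and $\|H^{-1}\|>1/\epsilon$. If $\chi=1$ on a long enough interval, the compact self-adjoint operator $\chi^{1/2}H^{-1}\chi^{1/2}$ also has norm greater than $1/\epsilon$. It therefore has an eigenfunction $\phi$ with eigenvalue $1/s_0$, $|s_0|<\epsilon$. We take $J=H^{-1}\chi^{1/2}\phi$.
\end{proof}

\subsection{Perturbation of the metric}
We use the usual perturbations along a geodesic, as in \cite{KT,CP}. Call $t$ a \emph{simple time} of a homoclinic geodesic if its position in $M$ at time $t$ is not on $\gamma$ and is not visited at any other time. The closure of the geodesic in $M$ is its union with $\gamma$, and crossings are transverse. So the other times form a closed countable set.

Let $V(t)$ be smooth and compactly supported in the simple times. Let $(t,\nu)$ be Fermi coordinates, and let $\omega\in C_c^\infty(\R)$ equal $1$ near $0$. For $j=2,3$ and small $r$, consider the metric
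\begin{equation}\label{pert}
e^{2\psi}g,\qquad\psi=-\tfrac12V(t)\nu^j\omega(\nu/r).
\end{equation}
It agrees with $g$ near $\gamma$ and near the rest of the geodesic, and the geodesic remains a unit speed geodesic. For $j=2$, the curvature along it becomes $\mathsf K+V$, and $\|\psi\|_{C^2}\le C\sup|V|+O(r)$ with $C$ depending only on $g$. For $j=3$, the curvature along it is unchanged and $\|\psi\|_{C^2}=O(r)$.

\begin{proof}[Proof of Theorem \ref{T4}]
Take $\eta,\chi,s_0$ and $J$ from Lemma \ref{L:zero}. Choose $z^\pm$ so that $\supp\chi$ lies inside the time interval between them. Let $N(s)\in SL_2(\R)$ be the transfer matrix of $J''+(\mathsf K+s\chi)J=0$ from $z^-$ to $z^+$, in the bases $(\partial_\theta,\partial_I)$. Up to a constant factor, $N_{21}(s)$ is the Wronskian of the solutions which decay at $-\infty$ and at $+\infty$. So $N_{21}(s_0)=0$, and $N_{21}'(s_0)$ is a nonzero multiple of $\int\chi J^2>0$.

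\emph{Step 1: the linear condition.} By the inclination lemma, for large $k$ there is a homoclinic orbit $\eta_k$ which follows $\eta$ twice. Its transition map is $\tilde P_1=P_1P_0^kP_1$, and both of its excursions converge to that of $\eta$. On the two excursions choose smooth functions $\chi_k^1,\chi_k^2$ with values in $[0,1]$ and support in the simple times, which converge to $\chi$ in $L^1$ after translation.

Apply \eqref{pert} with $j=2$ and $V=s\chi_k^1+s'\chi_k^2$. By \eqref{passage}, the differential of $\tilde P_1$ becomes
\[
N^2(s')\begin{pmatrix}1&\tau_k\\0&1\end{pmatrix}N^1(s),\qquad\tau_k=\frac1I+k\frac{\mu'(I)}{\mu(I)}.
\]
Here $|I|\asymp e^{-\lambda\ell k}$, so $|\tau_k|\to\infty$. The unimodular matrices $N^1$ and $N^2$ converge to $N$ locally uniformly as $k\to\infty$. The product fixes $\partial_\theta$ if and only if
\[
N^1_{21}(s)=-N^2_{21}(s')=\tau_k^{-1}\big(N^2_{22}(s')-N^1_{11}(s)\big).
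\]
As $k\to\infty$, this system converges uniformly, on a small square about $(s_0,s_0)$, to $N_{21}(s)=N_{21}(s')=0$. The limit system has a nondegenerate zero. By degree theory, for large $k$ there is a solution with $|s|,|s'|<\epsilon$.

A unimodular matrix which fixes $\partial_\theta$ preserves $dI$. So, after a perturbation of size $O(\epsilon)$ in $C^2$, the function $I\circ\tilde P_1-I$ has a critical point on $\eta_k$. The metric is unchanged near $\gamma$ and near the two tails of $\eta_k$, so the coordinates $(x,y)$ remain normal form coordinates there.

\emph{Step 2: the Hessian.} Now apply \eqref{pert} with $j=3$, on a short interval of simple times in the first excursion. Write the current metric as $G(t,\nu)^2dt^2+d\nu^2$, with $G(t,0)=1$. With $t$ as time, nearby geodesics of the perturbed metric follow the Hamiltonian $-G\sqrt{e^{2\psi}-(\nu^*)^2}$, where $\nu^*$ is dual to $\nu$. The perturbation adds $\frac12V(t)\nu^3$ to this Hamiltonian, modulo terms of order four.

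Let $\zeta$ denote the displacement from the homoclinic point in the coordinates $(\theta,I)$, and let $J_\zeta$ be the Jacobi field with initial data $\zeta$. Then $\tilde P_1$ is composed on the right with $\mathrm{id}+H_{\mathcal F}+O(|\zeta|^3)$, where
\[
\mathcal F(\zeta)=\tfrac12\int V(t)J_\zeta(t)^3\,dt.
\]
For distinct $t$ in a short interval, the linear forms $\zeta\mapsto J_\zeta(t)$ are pairwise independent. So their cubes span all cubic forms, and $\mathcal F$ can be any cubic form. Since $d\tilde P_1$ preserves $dI$, the quadratic part of $I\circ\tilde P_1-I$ changes by $H_{\mathcal F}I=\pm\partial_\theta\mathcal F$, which can be any quadratic form. We choose it so that the Hessian is nondegenerate and indefinite, and then take $r$ small.

The orbit $\eta_k$ is now a resonant tangency, and the total perturbation is arbitrarily small in $C^2$. The lower bound on $f_\delta$ follows from Theorem \ref{T3}.
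\end{proof}

\end{document}
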